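\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\W}{\mathcal W}
\newcommand{\Xs}{\mathcal X}
\newcommand{\D}{\mathcal D}
\newcommand{\bx}{\mathbf x}
\newcommand{\bz}{\mathbf z}
\newcommand{\bX}{\mathbf X}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bB}{\mathbf B}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\wt}{\widetilde}
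\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Unconditional Well-Posedness of Dyson's Model]
{Unconditional Well-Posedness of Dyson's Model in Infinite Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the infinite-dimensional stochastic differential equation for the bulk of Dyson's Brownian motion has a strong solution for every $\beta>0$ and every initial configuration at which its drift is defined. Pathwise uniqueness holds among all ordered solutions, with no assumption on their density or growth. The equation for the gaps has a solution if and only if $\sum_i(1+x_i^2)^{-1}<\infty$, and this solution is again unique. We also prove the convergence of general finite approximations, and deduce that the $\mathrm{Sine}_\beta$ process is invariant.
\end{abstract}

\maketitle

\section{Introduction}

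Dyson's model is the stochastic differential equation (SDE)
\begin{equation}\label{eq:DBM}
X_i(t)=X_i(0)+B_i(t)+\beta\int_0^t\phi_i(\bX(s))\,ds,\qquad i\in\Z,
\end{equation}
for particles $\cdots\le X_0\le X_1\le\cdots$ on the line, driven by independent standard Brownian motions $\bB=(B_i)$. Here $\beta>0$ and
\begin{equation}\label{eq:phi}
\phi_i(\bx):=\frac12\lim_{k\to\infty}\sum_{0<|j-i|\le k}\frac1{x_i-x_j}.
\end{equation}
It arises from the eigenvalue dynamics of \cite{Dyson} in the bulk of the spectrum.

Two features make \eqref{eq:DBM} hard to solve. The drift is singular at collisions, which do occur when $\beta<1$. Moreover, the series \eqref{eq:phi} typically converges only conditionally, so a solution might be influenced by what happens at infinity. Indeed, a related system with logarithmic interaction has several solutions from one initial configuration \cite{AM}. All uniqueness theorems for \eqref{eq:DBM} that we know of restrict the class of solutions.

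Near equilibrium and for $\beta=1,2,4$, the dynamics were constructed in \cite{Spohn,O12,O13}, and strong solutions in \cite{OT}. For general $\beta>0$, an unlabeled equilibrium diffusion is constructed in \cite{Suzuki}. Very recently, S.~Osada \cite{SO} obtained weak solutions associated with $\mathrm{Sine}_\beta$ for $\beta<1$. The construction of strong solutions for $\beta<1$ is recorded as open in \cite[Remark~1.6]{AS}.

Out of equilibrium, the main result is due to Tsai \cite{Tsai}. For $\beta\ge1$ he constructs a strong solution from strictly ordered configurations satisfying
\begin{equation}\label{eq:Tsai}
x_m=\rho m+O(|m|^{1-\alpha})\quad\text{as }|m|\to\infty,\qquad \rho>0,\ \alpha\in(0,1).
\end{equation}
If in addition some power, larger than one, of the gaps has bounded Ces\`aro means, he proves uniqueness among the solutions that obey both bounds locally uniformly in time. Assiotis and Li \cite{AL} treat more general finite approximations within this class. At $\beta=2$, extending \cite{KT}, they also construct a determinantal process from every configuration with summable inverse squares. They leave open the problem of finding labeled equations for very dense configurations.

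We remove the restrictions on $\beta$, on the initial condition, and on the class of solutions. Theorem~\ref{thm:main} gives a strong solution for all $\beta>0$ on the whole domain of \eqref{eq:phi}, and shows that there is no other solution. Theorem~\ref{thm:gap} gives a necessary and sufficient condition for solving the equation of the gaps. It includes half-infinite systems, such as the edge limit studied in \cite{OTAiry,HZ}.

The main idea is that no regularity needs to be assumed, because the equation propagates enough of it \emph{backward} in time. A block of $n$ particles can widen by at most $O(\sqrt n)$ in bounded time, whereas at any time when the drift is defined one has $|X_n|\gg\sqrt{|n|}$. The resulting bound is just what is needed to close a weighted $\ell^1$ estimate between two arbitrary solutions.

\subsection{Definitions and Statement of the Results}
Throughout, $\beta>0$ is fixed and $I\subset\Z$ is a nonempty interval, finite or infinite. A \emph{configuration} is a nondecreasing sequence $\bx\in\R^I$, and $\W^I$ is the set of strictly increasing ones. Put
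\[
\jb y:=\sqrt{1+y^2},\qquad h(y):=\frac y{1+y^2},\qquad
a(\bx):=\sum_{j}\jb{x_j}^{-2},\qquad p(\bx):=\lim_{k\to\infty}\sum_{|j|\le k}h(x_j).
\]
Let $\Xs^I$ be the set of configurations with $a(\bx)<\infty$, and let
\[
\D:=\{\bx\in\Xs^\Z:\ p(\bx)\text{ exists in }\R\}.
\]
By Lemma~\ref{lem:domain} below, $\D\cap\W^\Z$ is exactly the set on which all the limits \eqref{eq:phi} exist.

We work on a filtered probability space satisfying the usual conditions, on which $\bB$ is a Brownian motion for the filtration. A \emph{solution} of \eqref{eq:DBM} is an adapted, configuration-valued process with continuous coordinates such that, almost surely, the integrands are defined for Lebesgue-a.e.\ $s$, they are locally integrable, and \eqref{eq:DBM} holds. A solution is \emph{strong} if it is adapted to the augmented filtration of $\bB$. The same conventions apply to the other equations below.

\begin{theorem}\label{thm:main}
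\begin{enumerate}[label=(\alph*)]
\item[]
\item For every $\bx\in\D$, equation \eqref{eq:DBM} has a strong solution $\bX$ starting from $\bx$. Almost surely, $\bX(t)\in\D$ for all $t\ge0$.
\item Any two solutions of \eqref{eq:DBM} with the same initial condition and the same Brownian motions are indistinguishable.
\item If $\beta\ge1$, then almost surely $\bX(t)\in\W^\Z$ for all $t>0$. If $\beta<1$, then almost surely every two neighbors collide at some positive time.
\end{enumerate}
\end{theorem}

The space $\D$ contains all configurations satisfying \eqref{eq:Tsai}. It also contains every symmetric element of $\Xs^\Z$, such as $x_j=\sgn(j)|j|^q$ with $q>1/2$. Thus the density may be zero or infinite, or may fail to exist, and particles may start at the same point.

The gaps obey an equation that needs no principal value. For $\bx\in\Xs^I\cap\W^I$ define the absolutely convergent sum
\begin{equation}\label{eq:v}
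v_i(\bx):=h(x_i)+\sum_{j\ne i}\kappa(x_i,x_j),\qquad
\kappa(y,z):=\frac1{y-z}+h(z)=\frac{1+yz}{(y-z)\jb z^2}.
\end{equation}
Consider the equation
\begin{equation}\label{eq:free}
X_i(t)=X_i(0)+B_i(t)+\frac\beta2\int_0^t\big(v_i(\bX(s))-b(s)\big)\,ds,\qquad i\in I,
\end{equation}
for a pair $(\bX,b)$, where $b$ is a real, progressively measurable process. Since $b$ is free, \eqref{eq:free} constrains only the gaps. For $I=\Z$ it is equivalent to the gap equation \cite[(2.5)]{Tsai}: given a solution of the latter, take $X_0=x_0+B_0$ and $b=v_0(\bX)$.

\begin{theorem}\label{thm:gap}
Equation \eqref{eq:free} has a solution starting from a configuration $\bx\in\R^I$ if and only if $a(\bx)<\infty$, and it then has a strong solution. Any two solutions with the same initial condition and the same Brownian motions have indistinguishable gaps.
\end{theorem}

In particular, neither equation has a solution from $x_j=\sgn(j)|j|^q$ with $0<q\le1/2$.

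For finite $I$ the sum \eqref{eq:phi} is finite, and we call \eqref{eq:DBM} with $i\in I$ the \emph{finite system}. By \cite[Theorem~3.1 and its proof]{CL}, it has a pathwise unique strong solution from every configuration, for every $\beta>0$, and the inverse gaps are locally integrable in time. For $\beta\ge1$ it has no collisions at positive times \cite[Proposition~4.3.5]{AGZ}.

\begin{theorem}\label{thm:conv}
Let $\bx\in\D$. Let $\bx^n$ be finite configurations such that $x^n_j\to x_j$ for every $j\in\Z$ and $a(\bx^n)\to a(\bx)$. Let $\bX^n$ be the finite system starting from $\bx^n$, and put $\gamma_n:=p(\bx^n)-p(\bx)$. Then, for all $i$ and $T$,
\[
\sup_{t\le T}\big|X^n_i(t)+\tfrac\beta2\gamma_nt-X_i(t)\big|\longrightarrow0\quad\text{in probability.}
\]
\end{theorem}

The drift $\gamma_n$ is the one found in \cite{KO,AL}. Under their hypotheses, \cite{Tsai,AL} obtain almost sure convergence, which we do not claim here.

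Uniqueness does not depend on the rule used to sum the interaction. Given $\lambda\in\{0,1\}$ and any function $\nu:(0,\infty)\to\R$, consider, for locally finite configurations,
\begin{equation}\label{eq:other}
\phi^*_i(\bx):=\frac12\lim_{r\to\infty}\Big(\sum_{j\ne i:\ |x_j-\lambda x_i|<r}\frac1{x_i-x_j}-\nu(r)\Big).
\end{equation}
This includes the bulk equation of \cite{O12} and the Airy equation of \cite{OTAiry}.

\begin{corollary}\label{cor:other}
Theorem~\ref{thm:main}(b) remains true with $\phi_i^*$ in place of $\phi_i$ and any infinite interval $I$ in place of $\Z$.
\end{corollary}

Finally, Theorem~\ref{thm:conv} connects the solution with known point processes.

\begin{corollary}\label{cor:law}
\begin{enumerate}[label=(\alph*)]
\item[]
\item For $\beta=2$ and $\bx\in\D$, the process $\sum_i\delta_{X_i(t)}$, $t>0$, is the determinantal process of \cite[Theorem~A(i)]{AL} with roots $\bx$, quadratic parameter $0$, and linear parameter $\lim_k\sum_{|j|\le k,\,|x_j|>r_0}1/x_j$. Here the cutoff $r_0>0$ differs from all $|x_j|$.
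\item Let $\beta>0$, and let $\bx$ be the $\mathrm{Sine}_\beta$ process, independent of $\bB$ and labeled so that $x_0<0<x_1$. Then $\bx\in\D$ almost surely, and $\sum_i\delta_{X_i(t)}$ has the law $\mathrm{Sine}_\beta$ for every $t$.
\end{enumerate}
\end{corollary}

\begin{remark}
From $\bx\in\Xs^\Z\setminus\D$, where the drift \eqref{eq:phi} is undefined, equation \eqref{eq:DBM} has at most one solution, and its gaps must be those of Theorem~\ref{thm:gap}. We do not decide for which such $\bx$ a solution exists by entering $\D$ instantly.
\end{remark}

Section~\ref{sec:proof} reduces Theorems~\ref{thm:main} and~\ref{thm:gap} to four propositions, which are proved in Sections~\ref{sec:comp}--\ref{sec:pv}. Section~\ref{sec:conv} proves Theorem~\ref{thm:conv}, and Section~\ref{sec:cor} proves the corollaries.

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:gap}}\label{sec:proof}

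The letter $C$ denotes a finite constant depending only on $\beta$ and on the time horizon $T$. We extend a configuration from $I$ to $\Z$ by setting $x_j=-\infty$ to the left of $I$ and $x_j=+\infty$ to the right. Functions are extended to $\pm\infty$ by continuity. Define
\[
g(y):=\frac y{\jb y},\qquad w(y):=g'(y)=\jb y^{-3},\qquad
\dist(\bx,\wt\bx):=\sum_{j\in\Z}|g(x_j)-g(\wt x_j)|.
\]
Since $1-|g(y)|\le\jb y^{-2}$, this distance is finite whenever $a(\bx)$ and $a(\wt\bx)$ are. We often use that
\begin{equation}\label{eq:lip}
|f'|\le Lw\quad\text{implies}\quad\sum_j|f(x_j)-f(\wt x_j)|\le L\dist(\bx,\wt\bx).
\end{equation}
This applies in particular to $f(y)=\jb y^{-2}$.

\begin{lemma}\label{lem:domain}
Let $\bx\in\W^\Z$. All the limits \eqref{eq:phi} exist in $\R$ if and only if $\bx\in\D$. In that case $2\phi_i(\bx)=v_i(\bx)-p(\bx)$.
\end{lemma}

\begin{proof}
The $k$-th approximations $\phi_i^k$ in \eqref{eq:phi} satisfy
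\[
2(\phi^k_1-\phi^k_0)=\frac2{x_1-x_0}-\sum_{\substack{-k<j\le k\\ j\ne0,1}}\frac{x_1-x_0}{(x_1-x_j)(x_0-x_j)}-\frac1{x_{k+1}-x_1}-\frac1{x_0-x_{-k}}.
\]
Every subtracted term is positive, so convergence forces $a(\bx)<\infty$. When $a(\bx)<\infty$ we have $h(x_j)\to0$ as $|j|\to\infty$, and hence $2\phi_i^k=v_i(\bx)-\sum_{|j|\le k}h(x_j)+o(1)$.
\end{proof}

Thus the solutions of \eqref{eq:DBM} are the solutions of \eqref{eq:free} with $b=p(\bX)$. The same is true of finite systems.

\begin{proposition}[regularity]\label{prop:reg}
Every solution $(\bX,b)$ of \eqref{eq:free} satisfies, almost surely,
\[
\sum_j\sup_{t\le T}\jb{X_j(t)}^{-2}<\infty\qquad\text{for all }T<\infty.
\]
\end{proposition}

\begin{proposition}[uniqueness]\label{prop:unique}
Let $(\bX,b)$ and $(\wt\bX,\wt b)$ solve \eqref{eq:free} with the same $\bB$ and with $\bX(0)=\wt\bX(0)$. Almost surely, for all $t$, the difference $X_i(t)-\wt X_i(t)$ does not depend on $i$.
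\end{proposition}

Given finite systems $\bX^n$ starting from $\bx^n$ and numbers $\gamma_n$, we set
\begin{equation}\label{eq:Zn}
Z^n_i(t):=X^n_i(t)+\tfrac\beta2\gamma_nt,\qquad b^n(t):=p(\bZ^n(t))-\gamma_n.
\end{equation}
The pair $(\bZ^n,b^n)$ solves \eqref{eq:free} on the index set of $\bx^n$.

\begin{proposition}[existence]\label{prop:exist}
Let $I\ni0$ be infinite, let $\bx\in\Xs^I$, and let $\bx^n$ be its restriction to $I\cap[-n,n]$. Suppose that $p(\bx^n)-\gamma_n$ converges. Then \eqref{eq:free} has a strong solution $(\bZ,b)$ starting from $\bx$ such that, for all $T$,
\begin{equation}\label{eq:limit}
\sup_{t\le T}\big(\dist(\bZ^n(t),\bZ(t))+|b^n(t)-b(t)|\big)\longrightarrow0\quad\text{in probability.}
\end{equation}
Its collisions are as described in Theorem~\ref{thm:main}(c).
\end{proposition}

\begin{proposition}[principal value]\label{prop:pv}
In Proposition~\ref{prop:exist}, let $\bx\in\D$ and $\gamma_n=0$. Almost surely, $\sum_{|j|\le k}h(Z_j(t))\to b(t)$ as $k\to\infty$, locally uniformly in $t$.
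\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:gap}]
In Theorem~\ref{thm:gap}, necessity follows from Proposition~\ref{prop:reg} and uniqueness from Proposition~\ref{prop:unique}. Existence is known for finite $I$. For infinite $I$, relabel so that $0\in I$ and apply Proposition~\ref{prop:exist} with $\gamma_n=p(\bx^n)$.

For $\bx\in\D$ take $\gamma_n=0$ instead. By Proposition~\ref{prop:pv}, $\bZ(t)\in\D$ and $b(t)=p(\bZ(t))$ for all $t$, so $\bZ$ solves \eqref{eq:DBM}. This gives parts (a) and (c) of Theorem~\ref{thm:main}. Two solutions as in part (b) have the same gaps by Proposition~\ref{prop:unique}. Since $\phi_i$ depends only on the gaps, they have the same drift, and therefore coincide.
\end{proof}

\subsection{Outline of the Proof of Propositions~\ref{prop:reg}--\ref{prop:pv}}
Proposition~\ref{prop:reg} rests on a comparison of gaps. The use of gap monotonicity for \eqref{eq:DBM} is due to Tsai, and our backward estimate \eqref{eq:back} is a version for blocks of his estimate for one gap \cite[Lemma~3.2]{Tsai}. We derive it from the linear equation for the difference of two coupled systems, familiar from \cite{BEYY}.

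Finite systems preserve the coordinatewise order and contract the $\ell^1$ distance \cite{AGZ,BDLL}; the link between these two properties goes back to \cite{CT}. For Proposition~\ref{prop:unique} we prove a weighted form of this contraction. The weight $w$ decays fast enough for Proposition~\ref{prop:reg} to make the distance finite, and slowly enough to control the effect of distant particles, up to a common drift.

For Proposition~\ref{prop:exist} we combine the same estimate with the classical equation for the Stieltjes transform \cite{RS}, which controls $b^n$. Keeping such a parameter as part of the state is in the spirit of \cite{AM,HZ,AL}.

Proposition~\ref{prop:pv} concerns a series that need not converge absolutely. We first drop the noise and compare the system with its mirror image, by a maximum principle for partial sums. This is suggested by the preservation of majorization under operators that preserve real-rootedness \cite{BB}. A second $\ell^1$ estimate then restores the noise.

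\section{Comparison and Monotonicity}\label{sec:comp}

If $\bx,\bx'$ are strictly increasing and $D_l:=x_l-x'_l$, then
\begin{equation}\label{eq:c}
\frac1{x_j-x_l}-\frac1{x'_j-x'_l}=c_{jl}(D_l-D_j),\qquad c_{jl}=c_{lj}:=\frac1{(x_j-x_l)(x'_j-x'_l)}>0.
\end{equation}
In particular, on a common finite index set,
\begin{equation}\label{eq:l2}
\sum_j(x_j-x'_j)\big(\phi_j(\bx)-\phi_j(\bx')\big)\le0.
\end{equation}

\begin{lemma}\label{lem:comp}
Let $(\bX,b)$ solve \eqref{eq:free}, let $J\subset I$ be a finite interval, and let $\Lambda$ be a finite system indexed by $J$ and driven by $(B_j)_{j\in J}$. Almost surely,
\[
M(t):=\max_{i,j\in J,\ i\le j}\big[(X_j-X_i)(t)-(\Lambda_j-\Lambda_i)(t)\big]
\]
is nonincreasing.
\end{lemma}

\begin{proof}
The functions $D_l:=X_l-\Lambda_l$ are absolutely continuous, and hence so is $M$. For a.e.\ $t$ we have $\dot M=\dot D_j-\dot D_i$, where $(i,j)$ is a maximizing pair. We may assume $i<j$. By \eqref{eq:v} and \eqref{eq:c},
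\[
\frac2\beta\dot M=\sum_{l\in J\setminus\{j\}}c_{jl}(D_l-D_j)-\sum_{l\in J\setminus\{i\}}c_{il}(D_l-D_i)-\sum_{l\in I\setminus J}\frac{X_j-X_i}{(X_j-X_l)(X_i-X_l)}.
\]
The last sum is nonnegative. Maximality gives $D_l\le D_j$ for $l\ge i$, and $D_l\ge D_i$ for $l\le j$. So each $l\in[i,j]$ contributes a nonpositive amount. For $l>j$ in $J$ we have $c_{jl}\ge c_{il}$, and the contribution of $l$ is at most $c_{il}(D_i-D_j)\le0$. For $l<i$ we have $c_{il}\ge c_{jl}$, and the contribution is at most $c_{jl}(D_i-D_j)\le0$.
\end{proof}

If $J=[i,j]$, then $M(s)\le X_j(s)-X_i(s)$. Therefore, whatever the initial condition of $\Lambda$, almost surely
\begin{equation}\label{eq:back}
X_j(t)-X_i(t)\le X_j(s)-X_i(s)+\Lambda_j(t)-\Lambda_i(t)\qquad\text{for all }0\le s\le t.
\end{equation}

\begin{lemma}\label{lem:width}
If $|J|=n$, there is an initial condition for which the finite system $\Lambda$ satisfies
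$\PP(\sup_{t\le T}\max_j|\Lambda_j(t)|>C\sqrt n)\le e^{-n/16}$.
\end{lemma}

\begin{proof}
The zeros $\zeta_j$ of the Hermite polynomial $H_n$ satisfy $\sum_{l\ne j}(\zeta_j-\zeta_l)^{-1}=\zeta_j$ and $|\zeta_j|\le\sqrt{2n+1}$; see \cite[Chapter~VI]{Szego}. Hence $z_j(t):=\sqrt{\beta(1+t)}\,\zeta_j$ solves $\dot z_j=\beta\phi_j(\bz)$. Start $\Lambda$ from $\bz(0)$ and let $V:=\sum_j(\Lambda_j-z_j)^2$. By It\^o's formula and \eqref{eq:l2}, $V(t)\le N(t)+nt$, where $N$ is a local martingale with $d[N]=4V\,dt$. If $V$ reaches $2nT$ by time $T$, then $N$ reaches $nT$ while $[N]\le8nT^2$. By the exponential martingale inequality, this has probability at most $e^{-n/16}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reg}]
Assume that $I\supset\Z_{\ge0}$; after relabeling and reflection, it suffices to treat the sum over $j\ge0$ in this case. Use \eqref{eq:back} with $J=[0,n]$, Lemma~\ref{lem:width} with horizon $T+1$, and the Borel--Cantelli lemma. Almost surely, for all large $n$,
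\[
X_n(s)\ge X_n(t)-2\sup_{[0,T+1]}|X_0|-C\sqrt n\qquad\text{for all }s\le t\le T+1.
\]
The drift is defined at almost every time, so there is a random $t_*\in[T,T+1]$ with $a(\bX(t_*))<\infty$. The summable sequence $\jb{X_n(t_*)}^{-2}$ is eventually nonincreasing, hence is $o(1/n)$. Thus $X_n(t_*)/\sqrt n\to+\infty$. It follows that $\inf_{s\le T}X_n(s)\ge X_n(t_*)/2$ for all large $n$, which proves the claim.
\end{proof}

\section{Uniqueness, Proof of Proposition~\ref{prop:unique}}\label{sec:unique}

Fix a smooth $\chi:[0,\infty)\to[0,1]$ that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Let
\[
w_\eps(y):=\jb y^{-2}\int_0^{1/\jb y}\chi(r/\eps)\,dr.
\]
This function is smooth and compactly supported. It satisfies $0\le w_\eps\le w$ and $|w_\eps'|\le3w$, and $(w_\eps,w_\eps')\to(w,w')$ pointwise as $\eps\to0$. Put
\[
G_\eps(\bx):=\sum_iw_\eps(x_i)v_i(\bx).
\]
Here and below, $w_\eps(x_i)v_i(\bx)$ is read as $0$ if $x_i=\pm\infty$.

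\begin{lemma}\label{lem:kato}
Let $\bx,\wt\bx$ be strictly increasing configurations, possibly with different index sets, such that $A:=a(\bx)+a(\wt\bx)<\infty$.
\begin{enumerate}[label=(\alph*)]
\item We have $|G_\eps(\bx)|\le a(\bx)+a(\bx)^2$. The limit $G:=\lim_{\eps\to0}G_\eps$ exists, and
\[
|G(\bx)-G(\wt\bx)|\le C(1+A)\dist(\bx,\wt\bx).
\]
\item Let $s_i:=1$ if $x_i>\wt x_i$ and $s_i:=-1$ otherwise. With $\vee$ and $\wedge$ taken coordinatewise,
\[
\sum_is_i\big[w_\eps(x_i)v_i(\bx)-w_\eps(\wt x_i)v_i(\wt\bx)\big]
\le G_\eps(\bx\vee\wt\bx)-G_\eps(\bx\wedge\wt\bx)+2A\dist(\bx,\wt\bx).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Only finitely many $w_\eps(x_i)$ are nonzero, so we may symmetrize:
\[
G_\eps(\bx)=\sum_i(w_\eps h)(x_i)+\sum_{i<j}K_\eps(x_i,x_j),\qquad
K_\eps(y,z):=\frac{1+yz}{\jb y^2\jb z^2}\cdot\frac{\jb y^2w_\eps(y)-\jb z^2w_\eps(z)}{y-z}.
\]
We have $|1+yz|\le\jb y\jb z$ and
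\[
|\jb y^2w_\eps(y)-\jb z^2w_\eps(z)|\le|\jb y^{-1}-\jb z^{-1}|\le\frac{|y-z|}{\jb y\jb z}.
\]
Thus $|K_\eps(y,z)|\le\jb y^{-2}\jb z^{-2}$, uniformly in $\eps$. This gives the bound on $G_\eps$. By dominated convergence, $G(\bx)=\sum_i(wh)(x_i)+\sum_{i<j}K(x_i,x_j)$, where
\[
K(y,z)=-\frac1{\jb y^2\jb z^2}\cdot\frac{1+yz}{\jb y\jb z}\cdot\frac{y+z}{\jb y+\jb z}.
\]
The last two factors are bounded by $1$, and their $y$-derivatives are bounded by $2/\jb y$. Hence $|\partial_yK(y,z)|\le6w(y)\jb z^{-2}$. Since $K$ is symmetric and $|(wh)'|\le Cw$, the Lipschitz bound follows from \eqref{eq:lip}, by changing one argument of $K$ at a time.

(b) The finite entries of $\bx\vee\wt\bx$ and of $\bx\wedge\wt\bx$ are again strictly increasing. For $z\ne y$,
\[
\partial_z\kappa(y,z)=(y-z)^{-2}+h'(z)\ge(\jb z+|y|)^{-2}-\jb z^{-2}\ge-2|y|w(z).
\]
Suppose that $\bx'\le\bx''$ coordinatewise and that $x_i'=x_i''=y\in\R$. For $j\ne i$, the points $x'_j$ and $x''_j$ lie on the same side of $y$. Integrating the last inequality between them gives
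\[
v_i(\bx')\le v_i(\bx'')+2|y|\dist(\bx',\bx'').
\]
If $s_i=1$, apply this to the pairs $\bx\le\bx\vee\wt\bx$ and $\bx\wedge\wt\bx\le\wt\bx$. If $s_i=-1$, exchange the roles of $\bx$ and $\wt\bx$. In each case the distance is at most $\dist(\bx,\wt\bx)$. Multiply by $w_\eps(y)$ and sum over $i$, using $|y|w_\eps(y)\le\jb y^{-2}$.
\end{proof}

\begin{lemma}\label{lem:stab}
Let $(\bX,b)$ and $(\wt\bX,\wt b)$ solve \eqref{eq:free} with the same $\bB$, possibly on different index sets. Set
\[
\Psi:=\dist(\bX,\wt\bX),\qquad\Gamma:=1+a(\bX)+a(\wt\bX)+|b|+|\wt b|.
\]
Then $\Psi$ is continuous, $\Gamma$ is locally integrable, and
\begin{equation}\label{eq:stab}
\Psi(t)\le\Psi(0)+N(t)+C\int_0^t\Gamma\,(\Psi+|b-\wt b|)\,ds,
\end{equation}
where $N$ is a continuous local martingale with $N(0)=0$ and $d[N]\le9\Psi^2dt$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:reg}, the processes $\Psi$, $a(\bX)$ and $a(\wt\bX)$ are continuous, and only finitely many particles visit the support of $w_\eps$ during $[0,T]$. In particular
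\[
\sum_iw_\eps(X_i)\big(v_i(\bX)-b\big)=G_\eps(\bX)-b\sum_iw_\eps(X_i)
\]
is integrable on $[0,T]$. On this interval $G_\eps(\bX)$ is bounded, and $\sum_iw_\eps(X_i)$ is bounded away from zero once $\eps$ is small enough, depending on the path. Hence $b$ is locally integrable, and likewise $\wt b$.

Let $g_\eps(y):=\int_0^yw_\eps$ and $E_i:=g_\eps(X_i)-g_\eps(\wt X_i)$, and define $s_i(t)$ as in Lemma~\ref{lem:kato}. We claim that $d|E_i|=s_i\,dE_i$. If one of the two coordinates is infinite, this holds because $s_i$ is constant. Otherwise write $E_i=D_iF_i$, where
\[
D_i:=X_i-\wt X_i,\qquad F_i:=\int_0^1w_\eps(\wt X_i+rD_i)\,dr\ge0.
\]
Here $F_i$ is a semimartingale and $D_i$ is absolutely continuous. Thus $d|D_i|=s_i\,dD_i$, and the claim follows from the product rule.

Now apply It\^o's formula, sum over $i$, and use Lemma~\ref{lem:kato}(b):
\begin{align*}
\sum_i|E_i(t)|\le{}&\Psi(0)+\sum_i\int_0^ts_i\big(w_\eps(X_i)-w_\eps(\wt X_i)\big)\,dB_i\\
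&+\frac12\int_0^t\sum_i\Big(|w'_\eps(X_i)-w'_\eps(\wt X_i)|+\beta|bw_\eps(X_i)-\wt bw_\eps(\wt X_i)|\Big)\,ds\\
&+\frac\beta2\int_0^t\Big(G_\eps(\bX\vee\wt\bX)-G_\eps(\bX\wedge\wt\bX)+2\Gamma\Psi\Big)\,ds.
\end{align*}
Let $\eps\to0$. The left side tends to $\Psi(t)$. By Proposition~\ref{prop:reg}, Lemma~\ref{lem:kato}(a) and dominated convergence, each term on the right converges to the same expression with $w,G$ in place of $w_\eps,G_\eps$; for the stochastic integral the convergence is in probability. Call the limiting stochastic integral $N$. The bound on $[N]$ follows from \eqref{eq:lip}, which also bounds the integrand in the second line by $C\Gamma(\Psi+|b-\wt b|)$. Finally,
\[
\dist(\bX\vee\wt\bX,\bX\wedge\wt\bX)=\Psi,\qquad a(\bX\vee\wt\bX)+a(\bX\wedge\wt\bX)=a(\bX)+a(\wt\bX),
\]
so Lemma~\ref{lem:kato}(a) bounds the last integrand by $C\Gamma\Psi$.
\end{proof}

We use the following standard stochastic form of Gronwall's inequality.

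\begin{lemma}\label{lem:gron}
Let $V\ge0$ be continuous and adapted, and let $\Gamma\ge0$ be progressively measurable and locally integrable. Suppose that $V(t)\le u_0+N(t)+\int_0^t\Gamma V\,ds$ up to a bounded stopping time $\tau$, where $u_0$ is a constant and $N$ is a continuous local martingale with $N(0)=0$. Then, for $\delta,L>0$,
\[
\PP\Big(\sup_{t\le\tau}V(t)\ge\delta,\ \int_0^\tau\Gamma\,ds\le L\Big)\le e^Lu_0/\delta.
\]
\end{lemma}

\begin{proof}
Let $U\ge V$ be the right side of the assumed inequality. Stopped at $\tau$, the process $U(t)\exp(-\int_0^t\Gamma\,ds)$ is a nonnegative local supermartingale. Apply the maximal inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unique}]
We translate $\wt\bX$ so that its common drift matches $b$. For $c\in\R$,
\begin{equation}\label{eq:shift}
v_i(\bx+c)=v_i(\bx)+\Delta(\bx,c),\qquad\Delta(\bx,c):=\sum_j\big(h(x_j+c)-h(x_j)\big).
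\end{equation}
Moreover $|\partial_c\Delta(\bx,c)|\le2\jb c^2a(\bx)$. Since $a(\wt\bX)$ is locally bounded and $b,\wt b$ are locally integrable, Picard iteration gives an adapted solution of
\[
\dot c=\tfrac\beta2\big(\wt b-b+\Delta(\wt\bX,c)\big),\qquad c(0)=0,
\]
up to the time $\tau_L:=L\wedge\inf\{t:|c(t)|=L\}$, for each $L$. By \eqref{eq:shift}, the process $\wt\bX+c(\cdot\wedge\tau_L)$ solves \eqref{eq:free} with a common drift that equals $b$ on $[0,\tau_L]$. Lemma~\ref{lem:stab} and Lemma~\ref{lem:gron} with $u_0=0$ give $\bX=\wt\bX+c$ on $[0,\tau_L]$. On this interval $c$ therefore equals $X_i-\wt X_i$, a continuous function on $[0,\infty)$. Hence $\tau_L\to\infty$ as $L\to\infty$.
\end{proof}

\section{Existence, Proof of Proposition~\ref{prop:exist}}\label{sec:exist}

We begin with a bound that is uniform in the number of particles. For later use we allow the noise to be switched off. Let $\sigma\in\{0,1\}$ and $\gamma\in\R$, and let $\bZ$ solve
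\[
dZ_i=\sigma\,dB_i+\beta\phi_i(\bZ)\,dt+\tfrac\beta2\gamma\,dt
\]
on a finite index set. For $\operatorname{Im}\zeta>0$ put $m(\zeta):=\sum_j(Z_j-\zeta)^{-1}-\gamma$. It\^o's formula and symmetrization of the double sum give
\begin{equation}\label{eq:m}
dm=-\sigma\sum_j\frac{dB_j}{(Z_j-\zeta)^2}+\Big(\frac\beta2mm'+\frac{2\sigma^2-\beta}4m''\Big)dt,
\end{equation}
where primes denote derivatives in $\zeta$. Let $q_R:=|m(\ii R)|/R$.

\begin{lemma}\label{lem:apriori}
Let $0<\eps\le1\wedge(8\beta T)^{-1}$ and $R\ge1\vee\sqrt{4(2+\beta)T}$. If $q_R(0)\le\eps$, then
\[
\PP\Big(\sup_{t\le T}q_R(t)\ge2\eps\Big)\le\frac{8\sigma^2T}{\eps R^4}.
\]
\end{lemma}

\begin{proof}
At $\zeta=\ii R$ we have $\sum_j|Z_j-\zeta|^{-2}=\operatorname{Im}m/R\le q_R$. Therefore $|m'|\le q_R$, $|m''|\le2q_R/R$ and $\sum_j|Z_j-\zeta|^{-4}\le q_R/R^2$. Stop at time $T$ or when $q_R$ reaches $2\eps$. Up to then, the drift of $m/R$ contributes at most $T(2\beta\eps^2+(2+\beta)\eps R^{-2})\le\eps/2$ in modulus. The martingale part has second moment at most $2\sigma^2\eps TR^{-4}$. Doob's inequality at level $\eps/2$ completes the proof.
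\end{proof}

\begin{lemma}\label{lem:cauchy}
Let $\bx\in\Xs^I$, and let $\bx^n$ be finite configurations with $\dist(\bx^n,\bx)\to0$. Suppose that $p(\bx^n)-\gamma_n$ converges. Define $(\bZ^n,b^n)$ by \eqref{eq:Zn}, and let $m^n,q^n_R$ be the corresponding quantities above. Then
\begin{equation}\label{eq:q0}
\lim_{R\to\infty}\sup_nq^n_R(0)=0,
\end{equation}
and $\sup_{t\le T}\big(\dist(\bZ^n,\bZ^{n'})+|b^n-b^{n'}|\big)\to0$ in probability as $n,n'\to\infty$.
\end{lemma}

\begin{proof}
For $R\ge1$,
\begin{equation}\label{eq:mb}
|m^n(\ii R)-b^n|=\bigg|\sum_j\frac{1+\ii RZ^n_j}{(Z^n_j-\ii R)\jb{Z^n_j}^2}\bigg|\le\sum_j\min\big(1,R\jb{Z^n_j}^{-2}\big).
\end{equation}
The numbers $b^n(0)$ are bounded, and $(\jb{x^n_j}^{-2})_j$ converges in $\ell^1$ by \eqref{eq:lip}. So \eqref{eq:mb} implies \eqref{eq:q0}. We also have $a(\bZ^n)\le R^2q_R^n$ and, by \eqref{eq:mb}, $|b^n|\le Rq^n_R+Ra(\bZ^n)$. Lemma~\ref{lem:apriori} now shows that the random variables
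\begin{equation}\label{eq:tight}
\sup_{t\le T}\big(a(\bZ^n(t))+|b^n(t)|\big),\qquad n\ge1,
\end{equation}
are tight.

Apply Lemma~\ref{lem:stab} to $\bZ^n$ and $\bZ^{n'}$. Let $U\ge\Psi$ be the right side of \eqref{eq:stab}, and let $e:=b^n-b^{n'}$. We have $m^n(\ii)=b^n+\ii a(\bZ^n)$, and \eqref{eq:lip} applies to $\jb y^{-2}$, $(y-\ii)^{-2}$ and $(y-\ii)^{-3}$. Hence, at $\zeta=\ii$, the values of $m$ for the two systems differ by at most $|e|+C\Psi$, and those of $m'$ and $m''$ by at most $C\Psi$. Also $|m|,|m'|\le\Gamma$ for both systems. By the real part of \eqref{eq:m}, the drift of $e$ is bounded by $C\Gamma(\Psi+|e|)$, and $d[e]\le C\Psi^2dt$. It\^o's formula for $V:=U^2+e^2$ therefore gives
\[
V(t)\le V(0)+\text{(local martingale)}+C\int_0^t\Gamma V\,ds.
\]
Since $V(0)\to0$ as $n,n'\to\infty$, Lemma~\ref{lem:gron} and the tightness of \eqref{eq:tight} finish the proof.
\end{proof}

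\begin{proof}[Proof of Proposition~\ref{prop:exist}]
By Lemma~\ref{lem:cauchy}, the processes $(g(Z^n_j)-g(x_j))_j$ and $b^n$ converge in probability, locally uniformly in time, in $\ell^1$ and $\R$ respectively. This defines an adapted, ordered process $\bZ$ with coordinates in $[-\infty,\infty]$, and a continuous adapted process $b$, satisfying \eqref{eq:limit}. Pass to a subsequence along which the convergence is almost sure for all $T$. By \eqref{eq:lip}, $(\jb{Z^n_j}^{-2})_j$ converges in $C([0,T],\ell^1)$. Consequently
\begin{equation}\label{eq:tails}
\lim_{k\to\infty}\sup_n\sup_{t\le T}\sum_{|j|>k}\jb{Z^n_j(t)}^{-2}=0.
\end{equation}
By Lemma~\ref{lem:comp}, applied with $M(0)=0$, each gap of $\bZ^n$ is nonincreasing in $n$.

\emph{The limit is finite.} By this monotonicity, at a given time the coordinates $Z_j(t)$, $j\in I$, are all finite, or all $+\infty$, or all $-\infty$. We rule out $+\infty$; the other case is symmetric. If $I$ is unbounded below, $+\infty$ contradicts $\dist(\bZ(t),\bx)<\infty$. Otherwise let $i:=\min I$. As $\kappa(y,z)<0$ for $0\le y<z$, we have $v_i(\bZ^n)\le1$ whenever $Z^n_i\ge0$. So for $t\le T$,
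\[
Z_i^n(t)\le|x_i|+2\sup_{[0,T]}|B_i|+\frac\beta2\int_0^T(1+|b^n|)\,ds,
\]
which is bounded in $n$. Thus each $Z_j$, $j\in I$, is finite and continuous, and $Z_j^n\to Z_j$ locally uniformly.

\emph{The limit solves \eqref{eq:free}.} Fix a sample path, an index $i\in I$ and a time $t_0$. The set $J:=\{j:Z_j(t_0)=Z_i(t_0)\}$ is a finite interval. Choose a compact interval $\mathcal U$, a neighborhood of $t_0$ in $[0,\infty)$, on which the particles of $J$ stay at a positive distance from all others. For $l\in J$ write
\begin{equation}\label{eq:F}
v_l(\bZ^n)-b^n=\sum_{j\in J\setminus\{l\}}\frac1{Z^n_l-Z^n_j}+F^n_l,\qquad
F^n_l:=\sum_{j\in J}h(Z^n_j)+\sum_{j\notin J}\kappa(Z^n_l,Z^n_j)-b^n.
\end{equation}
By \eqref{eq:tails}, $F^n_l$ converges uniformly on $\mathcal U$ to the corresponding expression $F_l$ for $(\bZ,b)$. Fix $k\in J$ and add the equations for $Z^n_l$ over $l\in J$, $l\le k$. The interactions among these particles cancel, and we find that
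\[
\int_{\mathcal U}\ \sum_{l,j\in J,\ l\le k<j}\frac{ds}{Z^n_j-Z^n_l}
\]
is bounded in $n$. Each term is positive and nondecreasing in $n$. By monotone convergence, $(Z_j^n-Z_l^n)^{-1}\to(Z_j-Z_l)^{-1}$ in $L^1(\mathcal U)$ for all $l<j$ in $J$. Hence $Z_i$ is distinct from its neighbors a.e.\ on $\mathcal U$, and $v_i(\bZ^n)-b^n\to v_i(\bZ)-b$ in $L^1(\mathcal U)$. Finitely many such neighborhoods cover $[0,T]$, so we may pass to the limit in \eqref{eq:free}.

\emph{Collisions.} By Lemma~\ref{lem:comp}, $Z_{i+1}-Z_i$ is at most the gap of the two-particle system starting from $(x_i,x_{i+1})$. That gap is $\sqrt2$ times a Bessel process of dimension $1+\beta$, which for $\beta<1$ vanishes at some positive time.

Now let $\beta\ge1$. Fix a finite interval $J\subset I$, a rational $s\ge0$ and an integer $L\ge1$, and define $F_l$ as in \eqref{eq:F}. Let $\tau$ be the first time $t\ge s$ at which the block $J$ is within $1/L$ of another particle, or $\max_{l\in J}|F_l|\ge L$, or $t=s+L$. By Girsanov's theorem, the processes $B_l+\frac\beta2\int_0^\cdot F_l\mathbf 1_{[s,\tau)}\,dt$, $l\in J$, are independent Brownian motions under an equivalent measure. By \eqref{eq:l2}, $(Z_l)_{l\in J}$ agrees on $[s,\tau]$ with the finite system that they drive from time $s$. So the block has no collision in $(s,\tau]$. Any collision at a positive time would contradict this for one of the countably many triples $(J,s,L)$.
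\end{proof}

\section{The Principal Value, Proof of Proposition~\ref{prop:pv}}\label{sec:pv}

Fix $\bx\in\D$ and $T$. Since $\gamma_n=0$, the process $\bZ^n=\bX^n$ is the finite system starting from $(x_j)_{|j|\le n}$. For a configuration $\bxi$ indexed by $[-n,n]$, let
\[
\Theta(\bxi):=\max_{0\le k\le n}\Big|\sum_{|j|\le k}h(\xi_j)\Big|.
\]
Our goal is to show that, for every $\delta>0$,
\begin{equation}\label{eq:goal}
\lim_{R\to\infty}\sup_n\PP\Big(\sup_{t\le T}\Theta(\bX^n(t)/R)>\delta R\Big)=0.
\end{equation}

Choose $\bx'\in\W^\Z$ with $|x_j'-x_j|\le1$ for all $j$. Since $|h'(y)|\le\jb y^{-2}$, we have $\bx'\in\D$. Let $\bz=\bz^n$ solve
\begin{equation}\label{eq:ode}
\dot z_j=\beta\phi_j(\bz),\qquad z_j(0)=x'_j,\qquad|j|\le n.
\end{equation}
The solution is global and strictly ordered, because a smallest gap $y$ has derivative at least $\frac\beta y\big(1-\sum_{k\ge1}\frac1{k(k+1)}\big)=0$.

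Fix $0<\eps\le1\wedge(8\beta T)^{-1}$. In this section ``$R$ large'' means larger than a number that may depend on $\eps,\bx,\bx',\beta,T$, but not on $n$. For $\gamma=0$ we have $|p(\bZ/R)+\ii a(\bZ/R)|=R^2q_R$. So \eqref{eq:q0} and Lemma~\ref{lem:apriori} give, for $R$ large,
\begin{align}
a(\bz(t)/R)&\le2\eps R^2&&\text{for }t\le T,\label{eq:az}\\
a(\bX^n(t)/R),\ |p(\bX^n(t)/R)|&\le2\eps R^2&&\text{for }t\le\tau,\label{eq:aX}
\end{align}
where $\tau\le T$ is a stopping time with $\PP(\tau<T)\le8T/(\eps R^4)$.

We use the coordinate $\theta=\arctan y$, in which
\begin{equation}\label{eq:angle}
\jb y^{-2}=\cos^2\theta,\qquad h(y)=\sin\theta\cos\theta,\qquad\kappa(\tan\theta,\tan\varphi)=\cos^2\varphi\,\cot(\theta-\varphi).
\end{equation}
In particular, $\jb y^{-2}\kappa(y,z)$ is antisymmetric.

\begin{lemma}\label{lem:det}
For $R$ large, $\sup_{t\le T}\Theta(\bz(t)/R)\le C\eps R$.
\end{lemma}

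\begin{proof}
The mirror image $(-z_{-j})_j$ also solves \eqref{eq:ode}. Put
\[
\theta_j:=\arctan(z_j/R),\quad\wt\theta_j:=-\theta_{-j},\quad D_j:=\theta_j-\wt\theta_j,\quad S_l:=\sum_{j=-n}^lD_j,\quad M:=\max_{|l|\le n}|S_l|,
\]
and abbreviate $a=a(\bz/R)$, $p=p(\bz/R)$. For $r\in[0,1]$, the sequence $\theta^r_j:=\wt\theta_j+rD_j$ is strictly increasing in $j$. For smooth $f$ we have $f(\theta_j)-f(\wt\theta_j)=D_j\int_0^1f'(\theta_j^r)\,dr$, and $j\mapsto f'(\theta^r_j)$ has total variation at most $\pi\sup|f''|$. Summation by parts gives, for every index interval $J$,
\begin{equation}\label{eq:abel}
\Big|\sum_{j\in J}\big(f(\theta_j)-f(\wt\theta_j)\big)\Big|\le C(\sup|f'|+\sup|f''|)\,M.
\end{equation}
With $f=\sin\cdot\cos$ and $J=[-k,k]$, this yields $|p|\le\Theta(\bz/R)\le CM$. It remains to show that $M\le C\eps R$ on $[0,T]$.

\emph{Step 1: the initial value.} Since $\bx'\in\D$ and $1/y-h(y)=O(|y|^{-3})$, the series with terms $u_j:=1/x_j'+1/x'_{-j}$, $j$ large, converges. Choose $k_0$ such that $x'_{-k_0}<0<x'_{k_0}$ and all sums of $u_j$ over intervals in $(k_0,\infty)$ are at most $\eps/4$ in absolute value. For $j>k_0$,
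\[
D_j(0)=\arctan\frac R{|x'_{-j}|}-\arctan\frac R{x'_j}=-Ru_j\int_0^1\frac{dr}{1+R^2\big(r/x_j'+(1-r)/|x'_{-j}|\big)^2}.
\]
The integral lies in $[0,1]$ and increases with $j$. By summation by parts, sums of $D_j(0)$ over intervals in $(k_0,n]$ are at most $\eps R/4$ in absolute value. As $D_{-j}=D_j$, we get $M(0)\le\pi(2k_0+1)+\eps R/2\le\eps R$ for $R$ large.

\emph{Step 2: the equation for $S_l$.} By \eqref{eq:ode} and \eqref{eq:angle},
\[
\frac{2R^2}\beta\sum_{i\le l}\dot\theta_i=-\Phi_l(\theta)+\sum_{i\le l}\big(\sin\theta_i\cos^3\theta_i-p\cos^2\theta_i\big),
\]
where
\[
\Phi_l(\theta):=\sum_{i\le l<j}\cos^2\theta_i\cos^2\theta_j\cot(\theta_j-\theta_i).
\]
The same holds for $\wt\theta$, with $-p$ in place of $p$. Subtracting, and using \eqref{eq:abel} and $|p|\le CM$, we obtain
\begin{equation}\label{eq:Sdot}
\frac{2R^2}\beta\dot S_l\le-\big(\Phi_l(\theta)-\Phi_l(\wt\theta)\big)+C(1+a)M.
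\end{equation}
The function $M$ is locally Lipschitz. At almost every time there is an $l$ with $M=S_l$ and $\dot M=\dot S_l$, after exchanging $\theta$ and $\wt\theta$ if necessary. Fix such a time and such an $l$.

\emph{Step 3: the flux at the maximum.} We have $\Phi_l(\theta)-\Phi_l(\wt\theta)=\int_0^1\sum_iA_iD_i\,dr$, where $A_i:=\partial_i\Phi_l(\theta^r)$. From the identity
\[
\cos^2\vartheta\cot(\varphi-\vartheta)=\cos^2\varphi\cot(\varphi-\vartheta)+\tfrac12(\sin2\varphi+\sin2\vartheta)
\]
we see that the $\vartheta$-derivative of its left side is
\[
\psi_\varphi(\vartheta):=\frac{\cos^2\varphi}{\sin^2(\varphi-\vartheta)}+\cos2\vartheta.
\]
Therefore
\[
A_i=\sum_{j>l}\cos^2\theta^r_j\ \psi_{\theta^r_j}(\theta^r_i)\quad(i\le l),\qquad
A_i=-\sum_{j\le l}\cos^2\theta^r_j\ \psi_{\theta^r_j}(\theta^r_i)\quad(i>l).
\]
Note that $\psi_\varphi(\pm\pi/2)=0$. On $[-\pi/2,\varphi)$, the first term of $\psi_\varphi$ is positive and starts at $1$; it may decrease at first, and then it increases. Hence $\psi_\varphi$ has negative variation at most $1+2=3$ on this interval. By reflection, $-\psi_\varphi$ has negative variation at most $3$ on $(\varphi,\pi/2]$. Setting $A_{-n-1}=A_{n+1}=S_{-n-1}:=0$, we conclude that
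\[
\sum_{-n-1\le i\le n,\ i\ne l}(A_{i+1}-A_i)^-\le3\sum_j\cos^2\theta^r_j.
\]
Since $0\le S_l-S_i\le2M$, and this factor vanishes at $i=l$, summation by parts gives
\begin{equation}\label{eq:flux}
\sum_iA_iD_i=\sum_{i=-n-1}^n(A_{i+1}-A_i)(S_l-S_i)\ge-6M\sum_j\cos^2\theta_j^r.
\end{equation}
If $\theta_j\wt\theta_j\ge0$, then $\cos^2\theta^r_j\le\cos^2\theta_j+\cos^2\wt\theta_j$. The remaining indices form an interval on which $D_j$ has constant sign, and there we use $\cos^2\theta^r_j\le\cos^2\theta_j+|D_j|$. Hence $\sum_j\cos^2\theta^r_j\le2a+2M$.

Combining this with \eqref{eq:Sdot} and \eqref{eq:flux}, we get $\dot M\le CR^{-2}(1+a+M)M$ almost everywhere. By \eqref{eq:az}, $\dot M\le CM$ as long as $M\le R^2$. Together with Step~1, this gives $M\le C\eps R$ on $[0,T]$ for $R$ large.
\end{proof}

\begin{lemma}\label{lem:noise}
For $R$ large and $0<\delta\le1$,
\[
\PP\Big(\sup_{t\le\tau}\sum_{|j|\le n}\big|\arctan(X^n_j/R)-\arctan(z_j/R)\big|>(\delta+C\eps)R\Big)\le C\eps/\delta.
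\]
\end{lemma}

\begin{proof}
The difference $X^n_j-z_j$ now has a martingale part. To avoid local times, we average over translates of $\bz$. Let $\alpha(y):=\arctan(y/R)$, fix a smooth probability density $\varrho$ supported in $[0,1]$, and set
\[
\Psi_s:=\sum_j|\alpha(X^n_j)-\alpha(z_j+s)|,\qquad V:=\int\Psi_s\,\varrho(s)\,ds.
\]
We have $\alpha'(y)=R^{-1}\jb{y/R}^{-2}$, $|\alpha''|\le\alpha'$, and $\alpha'(y+s)\le C\alpha'(y)$ for $|s|\le2$. Thus \eqref{eq:az} gives
\begin{equation}\label{eq:V0}
V(0)\le C\eps R,\qquad|\Psi_s-V|\le C\eps R\quad\text{for }s\in[0,1],\ t\le T.
\end{equation}
Write $V=\sum_jH(X^n_j,z_j)$, where $H(y,z):=\int|\alpha(y)-\alpha(z+s)|\varrho(s)\,ds$. This function is $C^2$, and
\[
\partial_yH=\alpha'(y)\int\sgn(y-z-s)\varrho(s)\,ds,\qquad|\partial_y^2H|\le C\alpha'(y).
\]
By \eqref{eq:aX}, the It\^o correction in $dV$ is at most $C\eps R\,dt$ up to time $\tau$.

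Let $\bxi:=\bX^n/R$ and $\bxi^s:=(\bz+s)/R$. The rest of the drift of $V$ equals $\frac\beta{2R^2}\int Q_s\,\varrho(s)\,ds$, where
\[
Q_s:=2\sum_j\sgn(\xi_j-\xi_j^s)\big[\jb{\xi_j}^{-2}\phi_j(\bxi)-\jb{\xi^s_j}^{-2}\phi_j(\bxi^s)\big].
\]
We may discard the finitely many $s$ for which some $\xi_j=\xi_j^s$. The function $\phi_j$ is increasing in each coordinate other than the $j$-th. So, as in Lemma~\ref{lem:kato}(b), $Q_s\le E(\bxi\vee\bxi^s)-E(\bxi\wedge\bxi^s)$, where
\[
E(\bxi):=2\sum_j\jb{\xi_j}^{-2}\phi_j(\bxi)=\sum_j\jb{\xi_j}^{-2}h(\xi_j)-a(\bxi)p(\bxi).
\]
The last equality uses the antisymmetry of $\jb y^{-2}\kappa(y,z)$. By \eqref{eq:angle}, the functions $\jb y^{-2}$, $h(y)$ and $\jb y^{-2}h(y)$ are $1$-Lipschitz in $\arctan y$. It follows that
\[
Q_s\le\big(1+a(\bxi)+|p(\bxi)|+2\Psi_s\big)\Psi_s.
\]
Stop at $\tau$ or when $V\ge\delta R$. Until then $Q_s\le CR^2\Psi_s$, by \eqref{eq:aX} and \eqref{eq:V0}. Therefore
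\[
V(t)\le C\eps R+\text{(local martingale)}+C\int_0^tV\,dt'
\]
up to this stopping time. Lemma~\ref{lem:gron} gives $\PP(\sup_{t\le\tau}V\ge\delta R)\le C\eps/\delta$. Finally, $\Psi_0\le V+C\eps R$ by \eqref{eq:V0}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pv}]
As $h(y)$ is $1$-Lipschitz in $\arctan y$, Lemmas~\ref{lem:det} and~\ref{lem:noise} show that, for $R$ large and all $n$,
\[
\PP\Big(\sup_{t\le T}\Theta(\bX^n/R)>(\delta+C\eps)R\Big)\le\frac{C\eps}\delta+\frac{8T}{\eps R^4}.
\]
Letting $R\to\infty$ and then $\eps\to0$ proves \eqref{eq:goal}.

For $R\ge1$ we have $|h(y)-R^{-1}h(y/R)|\le R\jb y^{-2}$. Hence, for $k\le n$,
\[
\Big|b^n-\sum_{|j|\le k}h(X^n_j)\Big|=\Big|\sum_{k<|j|\le n}h(X^n_j)\Big|\le\frac2R\,\Theta(\bX^n/R)+R\sum_{|j|>k}\jb{X^n_j}^{-2}.
\]
Let $n\to\infty$ along the subsequence used in \eqref{eq:tails}, and then let $k\to\infty$. For each $R$, almost surely,
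\[
\limsup_{k\to\infty}\sup_{t\le T}\Big|b-\sum_{|j|\le k}h(Z_j)\Big|\le\liminf_{n\to\infty}\ \frac2R\sup_{t\le T}\Theta(\bX^n/R).
\]
The left side does not depend on $R$. By Fatou's lemma and \eqref{eq:goal}, it exceeds $2\delta$ with probability zero, for every $\delta>0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:conv}}\label{sec:conv}

Given $\eta>0$, choose $k$ with $x_{-k}<0<x_k$ and $\sum_{|j|>k}\jb{x_j}^{-2}<\eta$. By the hypotheses, $\bx^n$ has the same two properties for large $n$. Since $1-|g(y)|\le\jb y^{-2}$, we get $\limsup_n\dist(\bx^n,\bx)\le2\eta$. Thus $\dist(\bx^n,\bx)\to0$.

Now interlace the sequence $(\bx^n,\gamma_n)$ with the sequence $((x_j)_{|j|\le n},0)$. The initial values of $b^n$ converge to $p(\bx)$ along both, so Lemma~\ref{lem:cauchy} applies to the interlaced sequence. Along the second sequence the limit is $\bX$, by construction. Therefore
\begin{equation}\label{eq:distconv}
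\sup_{t\le T}\dist\big(\bX^n(t)+\tfrac\beta2\gamma_nt,\ \bX(t)\big)\longrightarrow0\quad\text{in probability},
\end{equation}
which implies the theorem.\qed

\section{Other Summation Rules and Equilibrium}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:other}]
Suppose that all the limits \eqref{eq:other} exist at $\bx$. Subtracting the truncated sums for two consecutive indices shows, as in Lemma~\ref{lem:domain}, that $a(\bx)<\infty$. Hence $2\phi_i^*(\bx)=v_i(\bx)-P(\bx,\lambda x_i)$, where
\[
P(\bx,u):=\lim_{r\to\infty}\Big(\sum_{|x_j-u|<r}h(x_j)+\nu(r)\Big).
\]
This limit takes the same value at all $u$ for which it exists. Indeed, for $|u|,|u'|\le L$ and large $r$, the two sums differ by at most $2r^{-1}\#\{j:||x_j|-r|\le L\}$. Since $a(\bx)<\infty$, this quantity is integrable at infinity against $dr/r$, so its lower limit is zero.

It follows that every solution also solves \eqref{eq:free}. By Proposition~\ref{prop:unique}, two solutions with the same data differ at each time by a translation. Moreover $P(\bx+c,u+c)=P(\bx,u)+\Delta(\bx,c)$. With \eqref{eq:shift}, this gives $\phi^*_i(\bx+c)=\phi_i^*(\bx)$ whenever both sides are defined. So the two solutions have the same drift, and they coincide.
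\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:law}]
By \eqref{eq:lip}, convergence in $\dist$ implies vague convergence of the counting measures.

(a) By \cite[Theorem~A(i)]{AL}, finite systems at $\beta=2$ converge in finite-dimensional distributions to the stated determinantal process under three conditions: their initial points converge to those of $\bx$; the sums $\sum_{|x^n_j|>r_0}1/x^n_j$ converge to the linear parameter; and the sums $\sum_{|x^n_j|>r_0}(x^n_j)^{-2}$ converge to the corresponding sum for $\bx$. These hold for the restrictions of $\bx$ to $[-n,n]$, and \eqref{eq:distconv} identifies the limit.

(b) By Brownian scaling we may take the intensity to be one. At time $t$, the $n$-particle system started at the origin has the Gaussian $\beta$-ensemble density, proportional to $\prod_{i<j}|x_i-x_j|^\beta\prod_ie^{-x_i^2/(2t)}$ \cite{RV}. Let $\bx^n$ have this law for $t_n:=2n/(\pi^2\beta)$, labeled so that $x^n_0<0<x_1^n$. The corresponding semicircle density of mass $n$ equals one at the origin, and $\bx^n$ converges in law to $\mathrm{Sine}_\beta$ \cite{VV}. The finite system $\bX^n(t)$ started from $\bx^n$ has, as a point process, the law of $\sqrt{1+t/t_n}\,\bx^n$. So it also converges in law to $\mathrm{Sine}_\beta$.

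Couple $\bx^n$ and $\bx$, independently of $\bB$, so that they converge vaguely almost surely. Let $N_n^+(r)$ and $N_n^-(r)$ count the points of $\bx^n$ in $(0,r]$ and $[-r,0)$, and define $N^\pm(r)$ likewise for $\bx$. By \cite{NV}, the mean square difference between $N_n^\pm(r)$ and the semicircle mass of the same interval is at most $C\log(2+r)$, uniformly in $n$. In particular,
\[
\EE\,N^\pm_n(r)^2\le C\jb r^2,\qquad\EE|N^+_n(r)-N^-_n(r)|^2\le C\log(2+r).
\]
By Fatou's lemma the same bounds hold for $N^\pm$, and $N_n^\pm(r)\to N^\pm(r)$ in $L^1$ for each $r$. Integration by parts gives
\[
a(\bx)=\int_0^\infty(N^++N^-)\frac{2r}{\jb r^4}\,dr,\qquad
\sum_{|j|\le k}h(x_j)=-\int_0^\infty\big(N^+\wedge k-N^-\wedge(k+1)\big)h'\,dr.
\]
By dominated convergence, almost surely $\bx\in\D$ and $p(\bx)=-\int_0^\infty(N^+-N^-)h'\,dr$. The same formulas for $a$ and $p$ hold for $\bx^n$. Hence $a(\bx^n)\to a(\bx)$ and $p(\bx^n)\to p(\bx)$ in $L^1$, and almost surely along a subsequence. Applying \eqref{eq:distconv} conditionally on the initial data, with $\gamma_n\to0$, we find that $\bX^n(t)\to\bX(t)$ vaguely in probability along this subsequence. Thus $\bX(t)$ has the law $\mathrm{Sine}_\beta$.
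\end{proof}

\end{document}
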